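\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Z}{\mathcal{Z}}
\DeclareMathOperator{\st}{st}

\title{The Independence Ratio of Subcubic Graphs with Forbidden Subgraphs Cannot Be Approximated}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Cames van Batenburg, Goedgebeur and Joret showed that forbidding six subgraphs raises the guaranteed independence ratio of triangle-free subcubic graphs from $\frac5{14}$ to $\frac38$. We prove that no general method can find such constants, even approximately. There are absolute constants $a<b$ such that no algorithm, given a finite family $\F$, can distinguish between two cases: some triangle-free subcubic $\F$-free graph has independence ratio at most $a$, or all these graphs have fractional chromatic number at most $1/b$.

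The proof amplifies the undecidability theorem behind the disproof of the Aldous--Lyons conjecture. The gap in that theorem depends on the input. We turn it into an arbitrarily large constant factor, on graphs of fixed degree.
\end{abstract}

\section{Introduction}

Unless stated otherwise, graphs are finite and simple. We write $|G|$ for the order of a graph $G$, $\alpha(G)$ for its independence number and $\chi_f(G)$ for its fractional chromatic number. A graph is \emph{subcubic} if its degrees are at most $3$, and \emph{$\F$-free} if it has no subgraph isomorphic to a member of $\F$. For a finite family $\F$, put
\[
i(\F):=\inf\{\alpha(G)/|G| : G \text{ is triangle-free, subcubic and $\F$-free}\}.
\]

Staton~\cite{S79} proved that $i(\emptyset)=\frac5{14}$. Heckman and Thomas~\cite{HT06} obtained the ratio $\frac38$ for planar graphs. Fraughnaugh and Locke~\cite{FL95} had conjectured that six forbidden subgraphs could take the place of planarity, and this was confirmed in 2020.

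\begin{theorem}[Cames van Batenburg, Goedgebeur and Joret~\cite{CGJ}]\label{th:CGJ}
There is an explicit family $\F_0$ of six graphs with $i(\F_0)=\frac38$. Its members are the only $2$-connected triangle-free subcubic graphs $G$ with $\alpha(G)<\frac38|G|$.
\end{theorem}

There is a parallel line of work on fractional colorings. Dvo\v{r}\'ak, Sereni and Volec~\cite{DSV} strengthened Staton's theorem to $\chi_f\le\frac{14}5$, and Dvo\v{r}\'ak, Lidick\'y and Postle~\cite{DLP} reached $\frac{11}4$ by forbidding two graphs. In~\cite{CGJ} it is conjectured that forbidding $\F_0$ gives $\frac83$. We do not settle that conjecture here.

Each of these results treats one class of graphs through a long case analysis. One would like a general method that takes $\F$ and finds the right constant, at least to a prescribed accuracy. We show that there is none.

\begin{theorem}[Main theorem]\label{th:main}
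For every integer $g\ge4$ there is $r_g<\frac12$ with the following property. For every rational $r\in(r_g,\frac12)$ there are rationals $a<r<b$ and an algorithm that turns a Turing machine $M$ into a finite family $\F_M$ of graphs such that:
\begin{enumerate}
\item[(i)] if $M$ halts, then some $\F_M$-free subcubic graph $G$ of girth at least $g$ has $\alpha(G)\le a|G|$;
\item[(ii)] if $M$ does not halt, then every $\F_M$-free subcubic graph $G$ has $\chi_f(G)\le1/b$, and hence $\alpha(G)\ge b|G|$.
\end{enumerate}
\end{theorem}

The point is that $a$ and $b$ do not depend on $M$. Since the halting problem is undecidable, we obtain the following.

\begin{corollary}\label{cor:approx}
There is an absolute constant $\varepsilon_0>0$ such that no algorithm, given $\F$, computes $i(\F)$ with error at most $\varepsilon_0$. The same holds for the supremum of $\chi_f$ over triangle-free subcubic $\F$-free graphs.
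\end{corollary}

In particular, the problem ``is $i(\F)\ge r$?'' is undecidable for each rational $r\in(r_4,\frac12)$. For each rational $r\le\frac38$ it is decidable, by Theorem~\ref{th:CGJ}. Indeed, delete edges from a graph as long as $\alpha$ does not change. Each remaining component is $K_1$, $K_2$ or $2$-connected (see~\cite{CGJ}), so it suffices to inspect the $\F$-free members of $\F_0$.

The obstruction applies to every kind of proof that a computer can check, including proofs by reducible configurations, discharging or semidefinite programming.

\begin{corollary}\label{cor:zfc}
There are rationals $a<b$ with the following property. If ZFC is consistent, then there is a finite family $\F$ such that every triangle-free subcubic $\F$-free graph $G$ has $\chi_f(G)\le1/b$, but ZFC does not prove that all these graphs satisfy $\alpha(G)>a|G|$.
\end{corollary}

\begin{proof}
If $M$ halts, a finite graph refutes the latter statement for $\F_M$, so ZFC does not prove it. If ZFC proved it whenever $M$ does not halt, a search through all proofs would enumerate the non-halting machines.
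\end{proof}

Undecidability is known elsewhere in extremal graph theory. Hatami and Norine~\cite{HN} established it for linear inequalities between densities in dense graphs, Li and Liu~\cite{LL} for exact hypergraph Tur\'an problems, and Cs\'oka~\cite{C11} for neighborhood statistics of bounded-degree graphs. These results concern exact questions. The work closest to ours, and our starting point, is the disproof of the Aldous--Lyons conjecture by Bowen, Chapman, Lubotzky and Vidick~\cite{BCLV,BCV}. They show that the best performance of a finite Schreier graph in a local test cannot be approximated to an accuracy given as part of the input. Lyons, Terlov and Vidny\'anszky~\cite{LTV} deduced that the regularity lemma for bounded-degree graphs is ineffective.

\subsection*{Proof approach}

Two difficulties separate~\cite{BCLV,BCV} from Theorem~\ref{th:main}. First, the gap and the degree there depend on the machine. Second, forbidding subgraphs cannot force any structure to be present: a graph may avoid a test by dropping edges or by splitting vertices. The next theorem deals with both.

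An \emph{$L$-labelled graph} has a label from $\{1,\dots,L\}$ on each edge. Given a class $\Z$ of such graphs, a \emph{chart} of an $L$-labelled graph is a homomorphism to a member of $\Z$ that preserves labels and is injective on edges. We call $\Z$ \emph{effective} if it comes with a procedure that lists, for each $s$, the connected $s$-vertex subgraphs of its members.

\begin{theorem}[Main technical theorem]\label{th:tech}
For every rational $\varepsilon\in(0,1)$ there are integers $d\ge1/\varepsilon$ and $L$ with the following property. There is an algorithm that turns a Turing machine $M$ into an integer $N\ge3$ and an effective class $\Z$ of bipartite $L$-labelled graphs of maximum degree at most $d^2$ such that:
\begin{enumerate}
\item[(i)] if $M$ halts, then some member of $\Z$ has average degree at least $d^2/2$;
\item[(ii)] if $M$ does not halt, then every $L$-labelled graph whose connected subgraphs on at most $N$ vertices all have charts has a vertex of degree at most $\varepsilon d^2$.
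\end{enumerate}
\end{theorem}

As in Dinur's proof of the PCP theorem~\cite{D07}, we amplify the gap by replacing edges with long walks. The main new step shows that even a small constant fraction of the walks is enough to rebuild a finite action that almost passes the test. For this we fold the walks together in the manner of Stallings~\cite{St83}, but only to a bounded depth, which is chosen by an energy increment. A variant of the zig-zag product~\cite{RVW} then makes the degree and the number of labels constant.

To deduce Theorem~\ref{th:main}, we replace vertices by bipartite gadgets and edges by long paths whose lengths record the labels. The independence ratio of the resulting graph is governed by a signed maximum cut problem, whose value detects the degree.

\subsection*{Paper organization}

Section~\ref{sec:prelim} collects the results that we quote. Section~\ref{sec:amp} contains the amplification step. Theorem~\ref{th:tech} is proved in Section~\ref{sec:tech} and Theorem~\ref{th:main} in Section~\ref{sec:main}. Section~\ref{sec:concl} lists open problems.

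\section{Preliminaries}\label{sec:prelim}

Let $S$ be a finite set, and let $B_j$ be the set of elements of length at most $j$ in the free group on $S$. An \emph{action} is a nonempty finite set $X$ with one permutation for each $s\in S$. The free group then acts on $X$ from the right. For $x\in X$ put $\st_j(x):=\{\gamma\in B_j:x\gamma=x\}$.

A \emph{test} consists of $S$, an integer $R\ge1$ and a family of subsets of $B_R$. A point $x$ is \emph{good} if $\st_R(x)$ belongs to this family, and \emph{bad} otherwise.

\begin{theorem}[Bowen, Chapman, Lubotzky and Vidick~\cite{BCLV,BCV}]\label{th:AL}
There is an algorithm that turns a Turing machine $M$ into a test and a rational $\lambda>0$ with the following properties. If $M$ halts, there are actions with an arbitrarily small proportion of bad points. If $M$ does not halt, the proportion of bad points is at least $\lambda$ in every action.
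\end{theorem}

This is the reduction from the halting problem to the sofic value in~\cite[Section~7]{BCLV}, which uses the main theorem of~\cite{BCV}. A test there is a finite probability distribution on conditions on the stabilizer. We call a point good if it meets all conditions of positive probability.

We need three more standard facts. The first follows from the Ramanujan graphs of~\cite{LPS} and the expander mixing lemma.

\begin{lemma}[Lubotzky, Phillips and Sarnak~\cite{LPS}]\label{le:LPS}
Let $d-1$ be a prime congruent to $1$ modulo $4$. For infinitely many $n$ there is a $d$-regular bipartite graph with $n$ vertices on each side and girth at least $\log_dn$, in which any sets $A,B$ on opposite sides span at most $d|A||B|/n+2\sqrt{d|A||B|}$ edges.
\end{lemma}

\begin{lemma}[Sauer and Spencer~\cite{SS}]\label{le:SS}
Two $n$-vertex graphs with maximum degrees $\Delta_1,\Delta_2$ satisfying $2\Delta_1\Delta_2<n$ can be placed on the same vertex set without a common edge.
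\end{lemma}

\begin{lemma}[Goemans and Williamson~\cite{GW}]\label{le:GW}
Given finitely many unit vectors $u_x$, there are random signs $\sigma_x\in\{\pm1\}$ such that $\Pr(\sigma_x\sigma_y\ne s)=\frac1\pi\arccos(s\langle u_x,u_y\rangle)$ for all $x,y$ and $s\in\{\pm1\}$.
\end{lemma}

Finally, for $b>0$ we have $\chi_f(G)\le1/b$ if and only if $G$ has a random independent set that contains each vertex with probability at least $b$. These probabilities can then be made equal to $b$.

\section{Amplifying the gap}\label{sec:amp}

Fix a test and integers $m,k\ge1$ and $K\ge k+R$. Put $\Sigma:=S\cup S^{-1}\cup\{1\}$ and $W:=\Sigma^k\times\Sigma^k$. When a sequence in $\Sigma^i$ is used as a group element, it stands for its product. For $w=(u,u')\in W$ put $\bar w:=u(u')^{-1}$. The \emph{type} of a point $x$ is $\st_{2K}(x)$. We call $x$ \emph{deep} if $x\gamma$ is good for all $\gamma\in B_k$.

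A \emph{network} consists of a nonempty finite set $V$, a set $\tau(v)\subseteq B_{2K}$ for each $v\in V$, and a set of \emph{arcs} $A\subseteq V\times W\times V$. Connectivity refers to the underlying undirected graph. A \emph{realization} of $U\subseteq V$ is a map $\varphi$ from $U$ to an action such that:
\begin{itemize}
\item $\varphi(v)$ is deep and has type $\tau(v)$, for each $v\in U$;
\item $\varphi(v)\bar w=\varphi(v')$ for each arc $(v,w,v')$ with $v,v'\in U$;
\item every point has at most $m$ preimages.
\end{itemize}

\begin{lemma}\label{le:amp}
Given a test, rationals $\lambda,\eta>0$ and an integer $m\ge1$, one can compute $k$, $K$ and $N_1$ with the following property. Suppose that every action has a proportion at least $\lambda$ of bad points. Then every network in which all connected sets of at most $N_1$ vertices have realizations satisfies $|A|<\eta|W||V|$.
\end{lemma}

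\begin{proof}
Choose a rational $\delta\in(0,1)$ and then positive integers $k,t$ such that
\[
9|\Sigma|^2|B_R|\sqrt\delta<\lambda,\qquad m(1-\delta)^k<\eta,\qquad (1+\delta)^t>m|\Sigma|^k.
\]
Put $c:=R+1$, $K:=k+c((k+1)t+1)$ and $N_1:=m|B_K|+1$. Suppose that a network as in the statement has $|A|\ge\eta|W||V|$. We will construct an action with too few bad points.

\medskip\noindent\textbf{Step 1: Folding.}
For $k\le j\le K$, consider the graph on $V\times B_j$ with the following edges, whenever both ends lie in $V\times B_j$:
\begin{itemize}
\item $(v,\bar w\gamma)$ is adjacent to $(v',\gamma)$ if $(v,w,v')\in A$;
\item $(v,\gamma)$ is adjacent to $(v,\gamma')$ if $\gamma(\gamma')^{-1}\in\tau(v)$.
\end{itemize}
Let $Y_j$ be its set of components, and let $[v,\gamma]$ be the component of $(v,\gamma)$. If $\varphi$ realizes $U$, then $\varphi(v)\gamma$ takes the same value at both ends of each edge inside $U\times B_j$.

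Each component involves fewer than $N_1$ vertices of $V$. Otherwise, some connected part of it involves exactly $N_1$ of them, and these form a connected set in the network. A realization maps this set into $zB_K$ for some point $z$, which is impossible since $N_1>m|B_K|$. Hence the set of vertices involved in any component has a realization. This gives two facts.
\begin{enumerate}
\item[(F1)] For each $y\in Y_j$ and $\gamma\in B_j$, at most $m$ vertices $v$ have $[v,\gamma]=y$.
\item[(F2)] $[v,\gamma]=[v,\gamma']$ if and only if $\gamma(\gamma')^{-1}\in\tau(v)$.
\end{enumerate}
Multiplying second coordinates on the right preserves both kinds of edges. So for $j+|\gamma|\le j'\le K$, the rule $[v,\omega]*\gamma:=[v,\omega\gamma]$ defines a map $Y_j\to Y_{j'}$.

\medskip\noindent\textbf{Step 2: Choosing the scale.}
For $0\le i\le k$ and $y\in Y_j$ put
\[
f_{i,j}(y):=|\Sigma|^{-i}\,\bigl|\{(v,u)\in V\times\Sigma^i:[v,u]=y\}\bigr|,\qquad E(i,j):=\sum_{y\in Y_j}f_{i,j}(y)^2.
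\]
The values of $f_{i,j}$ sum to $|V|$. By (F1), the nonzero ones lie between $|\Sigma|^{-k}$ and $m$. Hence $|\Sigma|^{-k}|V|\le E(i,j)\le m|V|$.

Pushing a nonnegative function forward along a map, that is, summing it over fibers, does not decrease its $\ell^2$-norm. Thus $E(i,j)$ is nondecreasing in $j$. As $j$ runs through $k,k+c,\dots,K$, each of the $k+1$ sequences $E(i,\cdot)$ grows by a factor above $1+\delta$ fewer than $t$ times. So we can fix $j\le K-c$ with
\begin{equation}\label{eq:stable}
E(i,j+c)\le(1+\delta)E(i,j)\qquad\text{for all }0\le i\le k.
\end{equation}
An arc $(v,(u,u'),v')$ gives $[v,u]=[v',u']$ in $Y_j$. Therefore $E(k,j)\ge|A|/|W|\ge\eta|V|$. Since $E(0,j)\le m|V|$, the choice of $k$ lets us fix $i<k$ with
\begin{equation}\label{eq:slow}
E(i+1,j)\ge(1-\delta)E(i,j).
\end{equation}

Write $f:=f_{i,j}$ and $E:=E(i,j)$. For $s\in\Sigma$, let $f_s$ be the pushforward of $f$ to $Y_{j+1}$ along $y\mapsto y*s$. Pushing $f_s$ forward to $Y_{j+c}$ along $y\mapsto y*s^{-1}$ gives $f_{i,j+c}$. So $\|f_s\|_2^2\le(1+\delta)E$ by~\eqref{eq:stable}. The mean of the functions $f_s$ is $\bar f:=f_{i+1,j+1}$, and $\|\bar f\|_2^2\ge(1-\delta)E$ by~\eqref{eq:slow}. Consequently $\sum_s\|f_s-\bar f\|_2^2\le2\delta|\Sigma|E$, and so $\|f_s-f_1\|_2^2\le4\delta|\Sigma|E$. By the Cauchy--Schwarz inequality,
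\begin{equation}\label{eq:inv}
\|f_s^2-f_1^2\|_1\le\|f_s-f_1\|_2\,\|f_s+f_1\|_2\le6\sqrt{\delta|\Sigma|}\,E.
\end{equation}

\medskip\noindent\textbf{Step 3: An almost invariant set.}
For $\theta\ge0$ let $\Omega_\theta:=\{y\in Y_j:f(y)^2>\theta\}$, so that $\int_0^\infty|\Omega_\theta|\,d\theta=E$. Say that $y\in\Omega_\theta$ \emph{collides} if $y*1=y'*1$ in $Y_{j+c}$ for some other $y'\in\Omega_\theta$. Note that $y*s=y'*s$ in $Y_{j+1}$ implies $y*1=y'*1$ in $Y_{j+c}$.

We have $\min\{f(y)^2,f(y')^2\}\le f(y)f(y')$. Hence the integral over $\theta$ of the number of colliding elements is at most $E(i,j+c)-E\le\delta E$.

For $z\in Y_{j+1}$, let $p(z)$ be the largest value of $f$ on the fiber $\{y:y*1=z\}$, or $0$ if the fiber is empty. Every other value $f(y)$ on this fiber satisfies $f(y)^2\le f(y)p(z)$. Therefore
\[
f_1(z)^2-p(z)^2\le2\Bigl(f_1(z)^2-\sum_{y*1=z}f(y)^2\Bigr),
\]
and summing over $z$ gives $\|f_1^2-p^2\|_1\le2\delta E$. If $z\in(\Omega_\theta*s)\setminus(\Omega_\theta*1)$, where both images are taken in $Y_{j+1}$, then $p(z)^2\le\theta<f_s(z)^2$. With~\eqref{eq:inv} we get
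\[
\int_0^\infty\bigl|(\Omega_\theta*s)\setminus(\Omega_\theta*1)\bigr|\,d\theta\le\bigl(6\sqrt{\delta|\Sigma|}+2\delta\bigr)E.
\]

Call $y\in\Omega_\theta$ \emph{faulty} if it collides, or if $y*s\notin\Omega_\theta*1$ in $Y_{j+1}$ for some $s\in S$. Non-colliding elements have distinct images under $y\mapsto y*s$. So the integral of the number of faulty elements is at most $9|\Sigma|^2\sqrt\delta\,E$. Fix $\theta$ such that $\Omega:=\Omega_\theta$ is nonempty and has at most $9|\Sigma|^2\sqrt\delta\,|\Omega|$ faulty elements.

\medskip\noindent\textbf{Step 4: The action.}
For $s\in S$ and non-faulty $y$, choose $ys\in\Omega$ with $y*s=(ys)*1$ in $Y_{j+1}$. This partial map is injective, because non-faulty elements do not collide. Extend it to a permutation of $\Omega$. This makes $\Omega$ an action. For $s\in S\cup S^{-1}$ we have
\begin{equation}\label{eq:step}
y*s=(ys)*1\quad\text{in }Y_{j+2},\qquad\text{if $y$ and $ys$ are non-faulty.}
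\end{equation}
For $s\in S^{-1}$ this follows by applying $*s$ to the identity $(ys)*s^{-1}=y*1$.

Let $y\in\Omega$ be such that $y\gamma$ is non-faulty for all $\gamma\in B_R$. Since $f(y)>0$, we can write $y=[v,\omega]$ with $\omega\in B_k$. Let $\gamma\in B_R$. Using~\eqref{eq:step} for each letter of $\gamma$ gives $y*\gamma=(y\gamma)*1$ in $Y_{j+c}$. As $y$ does not collide, (F2) yields
\[
y\gamma=y\iff[v,\omega\gamma]=[v,\omega]\text{ in }Y_{j+c}\iff\omega\gamma\omega^{-1}\in\tau(v).
\]
If $\varphi$ realizes $\{v\}$, the last condition says that $\gamma$ fixes $\varphi(v)\omega$. That point is good because $\varphi(v)$ is deep. Hence $y$ is good.

The proportion of bad points in $\Omega$ is thus at most $9|\Sigma|^2|B_R|\sqrt\delta<\lambda$, a contradiction.
\end{proof}

\section{Proof of Theorem~\ref{th:tech}}\label{sec:tech}

Put $\beta:=\varepsilon/8$, $\eta:=\beta/8$ and $m:=\lceil4\beta^{-3}\rceil$. Fix $d\ge16/\beta^2$ as in Lemma~\ref{le:LPS}. These numbers do not depend on $M$.

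Given $M$, compute the test and $\lambda$ of Theorem~\ref{th:AL}, and then $k,K,N_1$ from Lemma~\ref{le:amp}. Let $T:=2^{|B_{2K}|}$, which bounds the number of types. Find a graph as in Lemma~\ref{le:LPS} with $n>|W|+T^2d^5$. This graph and the other finite objects below can be found by exhaustive search.

\subsection{The construction}

Take two copies $I_0,I_1$ of this graph, where $I_i$ has sides $J$ and $P_i$. The set $J$ is shared, and $P_0,P_1$ are disjoint sets of \emph{ports}. Each copy defines a graph on $J$ of maximum degree below $d^2$, by joining elements with a common neighbor. Applying Lemma~\ref{le:SS} to these two graphs, we may assume that
\begin{equation}\label{eq:one}
\text{a port in $P_0$ and a port in $P_1$ have at most one common neighbor in $J$.}
\end{equation}
Choose $w_j\in W$ for each $j\in J$, using each element of $W$ at most $2n/|W|$ times. Let $c$ be a coloring of the vertices of $I_0\cup I_1$ with $(2d)^5$ colors, in which distinct vertices at distance at most $4$ get distinct colors.

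We refine $c$ so that the colors along a path reveal a type. Put $s:=\lfloor\log_dn\rfloor$.

\begin{lemma}\label{le:rigid}
There are maps $r_\tau\colon J\cup P_0\cup P_1\to\{1,\dots,d^{10}\}$, one for each $\tau\subseteq B_{2K}$, with the following property. Let $z_1\dots z_s$ and $z_1'\dots z_s'$ be paths, each contained in $I_0$ or in $I_1$. If $r_\tau(z_l)=r_{\tau'}(z_l')$ for all $l$, then $\tau=\tau'$ and $z_l=z_l'$ for some $l$.
\end{lemma}

\begin{proof}
Choose all values independently and uniformly. Consider two paths and $\tau,\tau'$ with $(\tau,z_l)\ne(\tau',z_l')$ for all $l$. The $s$ equations define a graph on at least $s$ random variables with no isolated vertex. A spanning forest of it has at least $s/2$ edges. So the equations all hold with probability at most $d^{-5s}<(d/n)^5$. There are at most $4nd^{s-1}\le n^2$ paths, and $T^2n^4(d/n)^5<1$.
\end{proof}

Put $c_\tau(z):=(c(z),r_\tau(z))$. For an action $X$ we define a labelled bipartite graph $Z(X)$. Its vertices are the pairs $(x,p)$ with $x$ deep and $p$ a port. The \emph{side} of $(x,p)$ is the index $i$ with $p\in P_i$.

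Whenever $j\in J$ and both $x$ and $x':=x\bar w_j$ are deep, we add a \emph{bundle}: the complete bipartite graph between $\{x\}\times N_{I_0}(j)$ and $\{x'\}\times N_{I_1}(j)$. If $\tau,\tau'$ are the types of $x,x'$, the edge from $(x,p)$ to $(x',p')$ in this bundle gets the label
\[
\bigl(c_\tau(p),\,c_\tau(j),\,c_{\tau'}(j),\,c_{\tau'}(p')\bigr).
\]
We call $c(j)$ the \emph{color} of this edge. The number of possible labels is $L:=((2d)^5d^{10})^4$, which does not depend on $M$.

By~\eqref{eq:one}, the bundles are edge-disjoint, and the neighbors of a vertex have distinct ports. These ports get distinct values under $c$. Each vertex lies in at most $d$ bundles, which have distinct colors. In particular, the degrees are at most $d^2$.

Let $\Z$ be the class of all graphs $Z(X)$. This class is effective. Indeed, a connected subgraph of order $l$, with its labels, is determined by the ball of radius $2kl+2K$ around one point of $X$. The partial permutations induced on that ball extend to an action on the ball. So it suffices to examine actions with at most $|B_{2kl+2K}|$ points.

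If $M$ halts, take $X$ with a proportion at most $1/(4|B_k|)$ of bad points. At least three quarters of its points are deep, so each $j$ gives at least $|X|/2$ bundles. Thus $Z(X)$ has at least $nd^2|X|/2$ edges and at most $2n|X|$ vertices. This proves (i).

\subsection{From a dense graph to a dense network}

Suppose that $M$ does not halt, and put $N:=\lceil\beta^{-2}\rceil nd^7N_1$. Let $Q$ be a labelled graph of minimum degree above $\varepsilon d^2$ whose connected subgraphs on at most $N$ vertices all have charts. We will contradict Lemma~\ref{le:amp}.

The labels of $Q$ determine the colors of its edges. Charts of stars show that each vertex sees at most $d$ colors, each at most $d$ times. Repeat the following operations as long as possible.
\begin{itemize}
\item If a color appears at a vertex, but fewer than $\beta d$ times, delete its edges at that vertex.
\item If a vertex sees fewer than $\beta d$ colors, delete the vertex.
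\end{itemize}
At most $2\beta d^2|Q|=\varepsilon d^2|Q|/4$ edges are deleted, so some remain. We keep the name $Q$ for the remaining graph. Its minimum degree is at least $\beta^2d^2\ge2$.

For a connected set $U\subseteq V(Q)$, a \emph{chart around $U$} is a chart of the subgraph formed by all edges that meet $U$. The value of $N$ is large enough for all the charts used below to exist. Since charts are injective on edges,
\begin{equation}\label{eq:mult}
\text{a chart around $U$ sends at most $\beta^{-2}$ vertices of $U$ to any one vertex.}
\end{equation}

Consider two edges at a vertex $v$. If a chart around $v$ sends $v$ to side $0$, their labels have the same entry $c(p)$ and different entries $c(p')$. For side $1$ it is the other way around. So the side of $v$ does not depend on the chart.

A \emph{block} is a component of the subgraph formed by the edges of one color. A chart sends each connected monochromatic subgraph into a single bundle. Hence a block has at most $d^2$ edges.

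For $i\in\{0,1\}$, form the incidence graph between the blocks and the vertices of side $i$. We call its components \emph{cells}. Each block lies in exactly one cell of each side. A \emph{chart around} a cell, or around a connected part of a cell, means a chart around the union of its blocks. Such a chart sends all vertices of this part into one set $\{x\}\times P_i$. By~\eqref{eq:mult}, no connected part has exactly $\lfloor\beta^{-2}n\rfloor+1$ vertices of $Q$. Hence a cell has at most $\beta^{-2}n$ vertices of $Q$.

Let $C$ be a cell of side $i$. A chart around $C$ determines a deep point $x$, of some type $\tau$. It also determines a homomorphism $\psi\colon C\to I_i$, which sends each vertex to its port and each block to the index $j$ of its bundle. The function $c_\tau\circ\psi$ can be read from the labels of $Q$.

\begin{lemma}\label{le:cell}
The type $\tau$ and the map $\psi$ do not depend on the chart. The image of $\psi$ contains at least $\beta n/2$ ports and at least $\beta n/2$ elements of $J$.
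\end{lemma}

\begin{proof}
Each node of $C$ has at least $\beta d\ge2$ neighbors with distinct values of $c\circ\psi$. For a vertex, these are its blocks. For a block, take a vertex of the block on side $1-i$ and use its neighbors in the block.

Hence $C$ has a walk with $s$ nodes along which values of $c\circ\psi$ two steps apart always differ. Suppose that another chart gives $\tau'$ and $\psi'$. Then $c_\tau\circ\psi=c_{\tau'}\circ\psi'$. Both images of the walk are non-backtracking, so they are paths, because $I_i$ has girth at least $s$. By Lemma~\ref{le:rigid}, $\tau=\tau'$, and $\psi$ agrees with $\psi'$ at some node. The neighbors of a vertex of $I_i$ have distinct colors, so this agreement spreads to all of $C$.

The image of $\psi$ has minimum degree at least $\beta d$. Let $A$ and $B$ be its two sides, with $|A|\le|B|$. Lemma~\ref{le:LPS} gives $\beta d|B|\le d|A||B|/n+2\sqrt d\,|B|$. Thus $|A|\ge(\beta-2/\sqrt d)n\ge\beta n/2$.
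\end{proof}

Define a network whose vertex set $V$ is the set of cells, each with the type given by Lemma~\ref{le:cell}. For each block, let $C_0,C_1$ be its cells of sides $0$ and $1$, and let $j$ be its index. A chart around both cells shows that they give the same $j$. Add the arc $(C_0,w_j,C_1)$.

Consider a connected set of at most $N_1$ cells. The union of their blocks is connected, and a chart around it assigns a point $\varphi(C)$ to each cell $C$. This point is deep and has the right type, and the arcs are respected. By~\eqref{eq:mult}, at most $2\beta^{-2}n$ vertices of these cells are sent into any one set $\{x\}\times(P_0\cup P_1)$. Each cell contains at least $\beta n/2$ vertices. So every point has at most $4\beta^{-3}\le m$ preimages under $\varphi$, and $\varphi$ is a realization.

Each cell contains blocks with at least $\beta n/2$ distinct indices $j$. These give at least $\beta|W|/4$ distinct elements $w_j$, and hence that many distinct arcs at the cell. The network therefore has at least $\beta|W||V|/8=\eta|W||V|$ arcs. This contradicts Lemma~\ref{le:amp} and completes the proof of Theorem~\ref{th:tech}. \qed

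\section{Proof of Theorem~\ref{th:main}}\label{sec:main}

Apply Theorem~\ref{th:tech} with $\varepsilon=1/1024$ to obtain $d\ge1024$ and $L$. Put $D:=d^2$ and $h:=2D(2D+1)+2gD^2$. Given $r$, let $\ell$ be an odd integer within distance $1$ of $(1-9/d)/(2-4r)$, and put
\[
\ell':=\ell+2h(L+1),\qquad a:=\frac12-\frac{1-8/d}{4\ell'},\qquad b:=\frac12-\frac{1-10/d}{4(\ell-2)}.
\]
As $r$ tends to $\frac12$, the number $\ell$ tends to infinity and $\frac12-r\sim(1-9/d)/(4\ell)$. So we can choose $r_g$ such that $a<r<b$ and $\ell'<2\ell$ whenever $r_g<r<\frac12$. In particular, $\ell>2h$. None of these numbers depends on $M$.

\subsection{The forbidden subgraphs}

Let $Z$ be an $L$-labelled graph of maximum degree at most $D$. Take a copy $K_z$ of $K_{D,D}$ for each vertex $z$. For each edge $zz'$, add one edge, called a \emph{link}, between $K_z$ and $K_{z'}$, in any way such that the links form a matching. Call the resulting graph $G_0$. Now modify $G_0$ as follows.
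\begin{itemize}
\item Replace each vertex by a path with $2D+1$ vertices. Attach its $D$ edges inside $K_z$ to positions $1,3,\dots,2D-1$ by a fixed rule, and its link, if any, to position $2D+1$.
\item Subdivide each edge of each $K_z$ exactly $2g$ times.
\item Replace each link that comes from an edge with label $i$ by a path with $\ell+2hi$ edges. We still call this path a link.
\end{itemize}
Any graph $G$ obtained in this way is a \emph{model} of $Z$. It is subcubic and has girth at least $g$. Each $K_z$ has become a bipartite graph on $h$ vertices, which we call a \emph{hub}.

Given $M$, compute $N$ and $\Z$ as in Theorem~\ref{th:tech}. Let $\F_M$ consist of all connected subcubic graphs on at most $10h\ell N$ vertices that are not subgraphs of any model of a member of $\Z$.

This family is computable. Indeed, a connected $s$-vertex subgraph of a model of $Z$ lies in a model of a connected subgraph of $Z$ with at most $2s$ vertices. Conversely, a model of a subgraph of $Z$ extends to a model of $Z$.

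\subsection{The machine halts}

Take $Z\in\Z$ with $e\ge D|Z|/4$ edges. Choose a side of $K_z$ uniformly and independently for each end of each link. Then attach the links to distinct vertices on these sides.

Fix a selection of one side in each $K_z$. The number of links with both ends on selected sides is binomial with parameters $e$ and $\frac14$. By Hoeffding's inequality, it is at most $e/4-2e/d$ with probability at most $\exp(-8e/D)<2^{-|Z|}$. So there is a choice of $G_0$ in which every selection has at least $e(1-8/d)/4$ such links. An independent set of $G_0$ lies within the sides of some selection, and the links form a matching. Hence
\[
\tfrac12|G_0|-\alpha(G_0)\ge\tfrac14e(1-8/d).
\]

Let $G$ be the corresponding model, and let $I$ be an independent set of $G$. Let $I_0$ be the set of vertices of $G_0$ whose paths contain $D+1$ vertices of $I$. These are then the vertices in odd positions, and every other such path contains at most $D$ vertices of $I$. An edge of $G_0$ that was subdivided $2t$ times contributes at most $t$ vertices to $I$, and at most $t-1$ if both its ends are in $I_0$. Therefore
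\[
|I|\le\tfrac12(|G|-|G_0|)+|I_0|-|E(G_0[I_0])|\le\tfrac12(|G|-|G_0|)+\alpha(G_0).
\]
Also $|G|\le e(\ell+2hL)+h|Z|\le e\ell'$. Together these bounds give $\alpha(G)\le a|G|$. Since $G$ is $\F_M$-free, (i) follows.

\subsection{The machine does not halt}

Let $H$ be an $\F_M$-free subcubic graph. We want a random independent set that contains each vertex with probability at least $b$.

By induction, we may assume that $H$ is connected and has minimum degree at least $2$. Indeed, a vertex of degree $1$ can be added whenever its neighbor is absent, and this has probability $1-b>b$. Every connected subgraph of $H$ on at most $10h\ell N$ vertices embeds in a model. All the embeddings used below are of this size.

Suppose first that $H$ is a cycle, which we may assume to be odd. Hubs are bipartite, and a cycle of a model that leaves a hub uses at least three links. So $|H|\ge3\ell$. A uniformly random maximum independent set contains each vertex with probability at least $\frac12-\frac1{6\ell}\ge b$.

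Otherwise, the edges of $H$ split into \emph{threads}. A thread is a path, possibly closed, whose ends have degree $3$ and whose inner vertices have degree $2$. A \emph{cluster} is a component of the graph formed by the vertices of degree $3$ and the threads of length less than $\ell$. The remaining threads are \emph{long}.

Whenever we embed a part of $H$, we include all edges at its vertices of degree $3$. These vertices then land in hubs. A thread shorter than $\ell$ cannot cross a link, so it stays in one hub. It follows that each cluster has at most $h$ vertices. Otherwise, some connected union of its threads would have more than $h$ and at most $h+\ell$ vertices, and would embed in one hub. Thus each cluster embeds in a hub and is bipartite.

Now embed a thread of length $t\in[\ell,3\ell)$ together with the clusters at its ends. The thread crosses one or two links. Hence its ends lie in different hubs, and therefore in different clusters. If it crosses exactly one link, with label $i$, then
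\begin{equation}\label{eq:label}
\ell+2hi\le t<\ell+2h(i+1)\le\ell'<2\ell.
\end{equation}
If it crosses two links, then $t\ge2\ell$.

Let $Q$ be the multigraph whose vertices are the clusters and whose edges are the threads of length in $[\ell,2\ell)$. Label each edge by the unique $i$ satisfying~\eqref{eq:label}. Given a connected subgraph of $Q$ on at most $N$ vertices, embed its clusters and threads in a model. Each cluster goes into one hub, and distinct threads cross distinct links with the right labels. This gives a chart.

The members of $\Z$ are simple and bipartite, so $Q$ is simple and triangle-free. By Theorem~\ref{th:tech}(ii), every subgraph of $Q$ has a vertex of degree at most $q:=\varepsilon d^2=(d/32)^2$. We can therefore orient $Q$ with all out-degrees at most $q$.

Fix a proper $2$-coloring of each cluster. A choice of signs $\sigma_x\in\{\pm1\}$ tells us in which clusters $x$ to exchange the two colors. A long thread with ends in clusters $x,y$ can then be properly colored exactly when $\sigma_x\sigma_y$ equals a certain sign, which depends only on the thread. Otherwise we call the thread \emph{frustrated}. For an edge $xy$ of $Q$, write $s_{xy}$ for this sign.

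We choose the signs using a signed version of the vectors of Carlson, Kolla, Li, Mani, Sudakov and Trevisan~\cite{CKL}. Take orthonormal vectors $e_x,e_x'$, two for each cluster $x$, and put
\[
u_x:=\frac1{\sqrt2}\Bigl(e_x+\frac1{\sqrt q}\sum_{x\to y}s_{xy}e_y+\kappa_xe_x'\Bigr),
\]
where $\kappa_x\ge0$ makes $u_x$ a unit vector. Since $Q$ is triangle-free, each edge $xy$ has $\langle u_x,u_y\rangle=s_{xy}/(2\sqrt q)=16s_{xy}/d$. Moreover, $|\langle u_x,u_y\rangle|\le\frac12$ for all $x\ne y$. With the random signs of Lemma~\ref{le:GW}, a long thread of length $t$ is frustrated with probability $P$, where
\[
P\le\begin{cases}
\frac12-\frac{16}{\pi d}\le\frac12\bigl(1-\frac{10}d\bigr)&\text{if }\ell\le t<2\ell,\\[1ex]
\frac23&\text{if }2\ell\le t<3\ell,\\[1ex]
1&\text{if }t\ge3\ell.
\end{cases}
\]
Since $1-10/d\ge\frac23$, in all three cases
\begin{equation}\label{eq:loss}
\frac{P}{2(t-2)}\le\frac{1-10/d}{4(\ell-2)}=\frac12-b.
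\end{equation}

Extend the $2$-coloring to all of $H$. Each frustrated thread gets exactly one monochromatic edge, chosen uniformly among its $t-2$ edges that avoid its ends. All other edges are properly colored. Take one of the two color classes uniformly at random, and delete a uniformly random end of each edge inside it. The result is an independent set.

Each vertex belongs to the chosen class with probability $\frac12$. A vertex of a cluster is never deleted. An inner vertex of a long thread is chosen and then deleted with probability at most $P\cdot\frac2{t-2}\cdot\frac14$, which is at most $\frac12-b$ by~\eqref{eq:loss}. So every vertex belongs to the independent set with probability at least $b$. This proves (ii) and completes the proof of Theorem~\ref{th:main}. \qed

\section{Conclusion}\label{sec:concl}

The problem ``is $i(\F)\ge r$?'' is decidable for $r\le\frac38$ and undecidable for $r_4<r<\frac12$. Our $r_4$ is extremely close to $\frac12$, and the gap $b-a$ is extremely small. Where does undecidability begin? In particular, is the problem decidable for $r=\frac25$? For fractional colorings, the conjecture of~\cite{CGJ} would give decidability of the corresponding problem for all $r\le\frac38$.

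Theorem~\ref{th:main} rules out a method that works for all families, but says nothing about any given one. We do not know whether $i(\F)$ can be an uncomputable real number for a single finite family $\F$. Nor do we know whether the infimum of the independence ratios of subcubic graphs of girth at least $g$ can be computed, to any given accuracy, from $g$.

\end{document}
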